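\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\Q}{\{-1,1\}^n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\xc}{\operatorname{xc}}
\newcommand{\rk}{\operatorname{rk}_+}
\newcommand{\CUT}{\mathrm{CUT}_n}
\newcommand{\PSD}{\mathrm{PSD}_n}
\newcommand{\cF}{{\cal F}}
\newcommand{\blt}{--\ }
\title{A Mrs. Gerber's-type central limit theorem for highly concentrated distributions, and the extension complexity of the cut polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
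\maketitle

\begin{abstract}
\noindent Let $X$ and $Y$ be independent random vectors in $\Q$ whose R\'enyi entropies of some order $q>1$ add up to at least $(1+H(\e))n$. We prove that $\ip XY/\sqrt n$ is distributed, up to a vanishing error, as the sum of a Gaussian of variance $4\e(1-\e)$ and an independent random variable. This variance is best possible.

\noindent We deduce that the cut polytope on $n$ vertices has extension complexity $2^{n-o(n)}$. Thus no linear programming formulation of the maximum cut problem is exponentially smaller than the list of all cuts. We also determine, for every approximation ratio, the exact exponent in the size of linear programs approximating the cut polytope and the positive semidefinite cone. Finally, we find the leading constant in the randomized communication complexity of the Gap-Hamming problem.
\end{abstract}

\section{Introduction}

This paper asks how much of the smoothing effect of noise on the boolean cube is forced by entropy alone.

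We write the cube as $\Q$. For $0\le\e\le\frac12$, the noise operator $T_\e$ takes the distribution of a random vector $X$ to that of the coordinatewise product $X\cdot Y$, where $Y$ is independent of $X$ and has independent coordinates, each equal to $-1$ with probability $\e$. Hypercontractivity measures the resulting smoothing by norms, and Mrs.\ Gerber's lemma \cite{WZ} measures it by entropy. The central limit theorem gives a third description. Whatever the value of $X$, the sum $\ip XY$ of the coordinates of $X\cdot Y$ has nearly Gaussian fluctuations, of variance $4\e(1-\e)n$.

{\it R\'enyi entropies}. For $q>1$ let $H_q(X)=-\frac1{q-1}\log\sum_x\Pr\{X=x\}^q$. Logarithms are to base $2$, and $H(\e)$ is the binary entropy function. A distribution is highly concentrated if its entropy falls short of $n$ by a constant fraction of $n$. The uniform distribution on an exponentially small subset of the cube is the basic example. Levhari and Samorodnitsky \cite{LS}, following \cite{PS,KS,YAC}, proved tight hypercontractive and Mrs.\ Gerber's-type inequalities in this range, with extremal examples built from Hamming spheres.

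In lower bounds for communication protocols and for linear programs, {\it both} $X$ and $Y$ are arbitrary highly concentrated vectors. All that is known is that they are independent and retain some entropy. We show that this is enough for the Gaussian fluctuations to persist, and that Hamming spheres are again extremal.

{\it Our results}. Throughout, $G$ is a standard Gaussian variable, independent of everything else, and $\Phi$ is its distribution function.

\begin{definition}\label{def:factor}
A real random variable $S$ has a {\it Gaussian factor of variance $w$, with error $\delta$}, if there is a real random variable $L$ such that for all $t\in\R$
\[
\left|\E e^{itS}-e^{-wt^2/2}\,\E e^{itL}\right|~\le~\delta\left(|t|+|t|^3\right).
\]
\end{definition}

For $\delta=0$ this says that $S$ is distributed as $L+\sqrt w\,G$. Our first result is a Mrs.\ Gerber's-type statement.

\begin{theorem}\label{thm:clt}
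Let $q>1$ and $0\le\e\le\frac12$. Let $X$ and $Y$ be independent random vectors in $\Q$ with
\[
H_q(X)+H_q(Y)~\ge~\big(1+H(\e)\big)\,n.
\]
Then $\ip XY/\sqrt n$ has a Gaussian factor of variance $4\e(1-\e)$, with error $C_q/\sqrt n$. Here $C_q$ depends only on $q$.

The variance cannot be increased. For $0<\e\le\frac12$ and even $n$ there are $X$ and $Y$, uniform on Hamming spheres, whose entropies add up to $(1+H(\e))n-O(\log n)$ and for which $\ip XY/\sqrt n$ converges in distribution to $\sqrt{4\e(1-\e)}\,G$.
\end{theorem}

Three comments are in order.

\blt The theorem is informative as soon as the entropies add up to $(1+c)n$, for any fixed $c>0$. This is the right threshold: if $X=(x,x)$ and $Y=(y,-y)$, with $x,y$ uniform in $\{-1,1\}^{n/2}$, then $\ip XY=0$.

\blt R\'enyi entropy cannot be replaced by Shannon entropy. Mixing each of these two vectors with a uniform vector raises its Shannon entropy, but leaves an atom of $\ip XY$ at zero.

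\blt Nothing is claimed about $L$, which may be large and far from Gaussian. What matters is that the law of $L$ is a {\it nonnegative} measure. For instance, the density proportional to $s^2e^{-s^2/2}$ is analytic and its Fourier transform has Gaussian decay. Yet it vanishes at zero, so it is not the convolution of a Gaussian with a probability measure.

{\it Linear programs}. The extension complexity $\xc(K)$ of a polytope $K$ is the least number of inequalities defining a polyhedron of which $K$ is an affine image. Equations are not counted. For a subset $\Omega$ of the sphere $\sqrt n\,S^{n-1}$ let
\[
C(\Omega)=\operatorname{conv}\left\{xx^T-I:~x\in\Omega\right\},\qquad \CUT=C\left(\Q\right),\qquad \PSD=C\left(\sqrt n\,S^{n-1}\right).
\]
Up to an affine isomorphism, $\CUT$ is the cut polytope of the complete graph on $n$ vertices, and also the correlation polytope on $n-1$ variables. It has $2^{n-1}$ vertices, so $\xc(\CUT)\le2^{n-1}$. The larger body $\PSD$ consists of the symmetric traceless matrices $A$ with $I+A\succeq0$. It is a translated base of the positive semidefinite cone.

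Fiorini, Massar, Pokutta, Tiwary and de Wolf \cite{FMPTW} proved that $\xc(\CUT)$ is exponential in $n$. The best lower bound we are aware of is $1.5^{n-1}$, due to Kaibel and Weltge \cite{KW}. Our main result determines the base of the exponential, both for exact and for approximate formulations.

\begin{theorem}\label{thm:cut}
We have
\begin{equation}\label{eq:exact}
\xc(\CUT)~\ge~2^{\,n-O(n^{5/6}\log n)}.
\end{equation}
More generally, fix $0<\alpha\le1$ and let $\e=\frac{1-\sqrt\alpha}2$. Every polytope $K$ with $\alpha\cdot\CUT\subseteq K\subseteq\PSD$ satisfies
\begin{equation}\label{eq:approx}
\xc(K)~\ge~2^{\,(1-H(\e))n-o(n)}.
\end{equation}
The exponent is optimal for every $\alpha$: some polytope $K$ with $\alpha\cdot\CUT\subseteq K\subseteq\CUT$ has only $2^{(1-H(\e))n+o(n)}$ vertices.
\end{theorem}

\blt Consider linear relaxations which approximate $\max_{x\in\Q}x^TAx$ within a factor $\alpha$, for all symmetric $A$ with zero diagonal. The optimal exponent in their size is the capacity of the binary symmetric channel with noise $\e$. It is attained by searching through a random list of cuts.

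\blt The proof applies to any family of cuts. For every nonempty $\Omega\subseteq\Q$ it gives $\xc(C(\Omega))+1\ge|\Omega|\cdot2^{-O(n^{5/6}\log n)}$. See Proposition~\ref{pro:rank}.

\blt The bound (\ref{eq:exact}) also holds for relaxations which are only required to compute the maximum cut of unweighted graphs (see Section~\ref{sec:cut}). In contrast, Williams' algorithm \cite{W} solves that problem in time $O(1.74^n)$.

The same method applies to the cone itself. Fawzi \cite{F} used hypercontractivity on the cube to show that polytopes approximating $\PSD$ within a constant factor have extension complexity $e^{\Omega(\sqrt n)}$, while $e^{O(n)}$ vertices are known to suffice \cite{AS}. We close this gap.

\begin{theorem}\label{thm:psd}
Fix $0<\alpha<1$. The least extension complexity of a polytope $K$ with $\alpha\cdot\PSD\subseteq K\subseteq\PSD$ is $(1-\alpha)^{-n/2+o(n)}$.
\end{theorem}

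{\it The Gap-Hamming problem}. Two players hold $x,y\in\Q$, are promised that $|\ip xy|\ge g\sqrt n$, and have to find the sign of $\ip xy$. Let $R_n(g,\eta)$ be the least worst-case number of bits exchanged by a public-coin protocol which errs with probability at most $\eta$ on every such input. The number of rounds is unrestricted. Chakrabarti and Regev \cite{CR} showed that this quantity is linear in $n$. We find the constant.

\begin{theorem}\label{thm:gh}
Fix $g>0$ and $0<\eta<\frac12$. Let $z=\Phi^{-1}(1-\eta)$, and define $\e$ by $1-2\e=z/\sqrt{z^2+g^2}$. Then
\[
R_n(g,\eta)~=~\big(1-H(\e)\big)\,n+o(n),
\]
and this is achieved by a one-way protocol.
\end{theorem}

All four theorems rest on the next claim, which makes no assumption on entropy. In it, $X$ is read from left to right and $Y$ is read from right to left. We write $X_{<j}=(X_1,\dots,X_{j-1})$ and $Y_{>j}=(Y_{j+1},\dots,Y_n)$.

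\begin{proposition}\label{pro:main}
Let $X$ and $Y$ be independent random vectors taking finitely many values in $[-\kappa,\kappa]^n$. Let $a_j$ and $\sigma_j^2$ be the conditional mean and variance of $X_j$ given $X_{<j}$. Let $b_j$ and $\tau_j^2$ be those of $Y_j$ given $Y_{>j}$. Set
\[
\Lambda=\sum_{j=1}^n\left(b_jX_j+a_jY_j-a_jb_j\right),\qquad V=\sum_{j=1}^n\sigma_j^2\tau_j^2 .
\]
Then for all real $\theta$, with $C$ depending only on $\kappa$,
\[
\left|\E e^{i\theta\ip XY}-\E e^{i\theta\Lambda-\theta^2V/2}\right|~\le~C\left(|\theta|+n|\theta|^3\right).
\]
\end{proposition}

{\it Related work}

The closest predecessor of Theorem~\ref{thm:clt} is the theorem of Rao and Yehudayoff \cite{RY}: if $X$ and $Y$ are uniform on sets with $|A||B|\ge2^{(1+c)n}$, then $\ip XY$ takes each value with probability $O_c(1/\sqrt n)$. This is an upper bound on probabilities, at a finer scale than ours. It does not exclude a limiting density with a zero, which is what Theorem~\ref{thm:cut} requires. The threshold $|A||B|=2^n$ goes back to \cite{AEP}. Anti-concentration for sets of density $2^{-cn}$, with a small $c$, underlies the Gap-Hamming bounds of \cite{CR,V,S}. Sharp constants for the related problem of estimating a small correlation from an unlimited supply of samples were found in \cite{HLPS}.

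The connection between linear programs and nonnegative factorizations is due to Yannakakis \cite{Y}. The bounds in \cite{FMPTW,KW}, and those for approximate formulations in \cite{BFPS,BM,BP}, use the unique disjointness matrix. We use the matrix studied in \cite{F}. Our way of testing a factorization is a form of the hyperplane separation bound (see \cite{R}).

Proposition~\ref{pro:main} is proved by Lindeberg's replacement method \cite{L}. Conditioning two sequences in opposite directions is familiar from the Csisz\'ar sum identity \cite{CK} and from direct sum arguments in communication complexity \cite{BBCR}. A continuous time reversal is used in the proof of the symmetrized Talagrand inequality in \cite{CFM}. The observation here is that, under such conditioning, the first order error of a replacement step is a {\it product} of two martingale increments, and so is summable.

The next three sections contain the proofs of Proposition~\ref{pro:main}, Theorem~\ref{thm:clt} and Theorem~\ref{thm:cut}. Two technical lemmas, and Theorems~\ref{thm:psd} and~\ref{thm:gh}, are left to Section~\ref{sec:rest}.

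\section{Proof of Proposition~\ref{pro:main}}

By rescaling we may take $\kappa=1$. We may also assume $|\theta|\le1$, since otherwise the claim is trivial. All implied constants in this section are absolute. For a complex random variable $U$, we write $\Var U=\E|U-\E U|^2$.

Let $G_1,\dots,G_n$ be independent standard Gaussians, independent of $(X,Y)$. Let $\xi_j=(X_j-a_j)(Y_j-b_j)$, so that
\[
X_jY_j=b_jX_j+a_j(Y_j-b_j)+\xi_j.
\]
We will replace this term by
\[
Z_j=b_jX_j+a_j(Y_j-b_j)+\sigma_j\tau_jG_j,
\]
which is a function of $X_{\le j}$, $Y_{\ge j}$ and $G_j$. Given $X$ and $Y$, the sum $Z=\sum_jZ_j$ is Gaussian with mean $\Lambda$ and variance $V$. Hence we have to compare $\E e^{i\theta\ip XY}$ with $\E e^{i\theta Z}$. Replacing the terms one at a time gives
\begin{equation}\label{eq:telescope}
e^{i\theta\ip XY}-e^{i\theta Z}~=~\sum_{j=1}^nA_jB_j\left(e^{i\theta\xi_j}-e^{i\theta\sigma_j\tau_jG_j}\right),
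\end{equation}
where
\[
A_j=\exp\Big(i\theta\Big(b_jX_j+\sum_{k>j}X_kY_k\Big)\Big),\qquad
B_j=\exp\Big(i\theta\Big(a_j(Y_j-b_j)+\sum_{k<j}Z_k\Big)\Big).
\]
The argument has two steps. We first estimate one summand of (\ref{eq:telescope}), and then add up the estimates.

{\it One summand}. Let $\cF_j$ be generated by $X_{<j}$, $Y_{>j}$ and $G_{<j}$. Write $\E_j$ and $\Var_j$ for the conditional expectation and variance given $\cF_j$. The variables $a_j,b_j,\sigma_j,\tau_j$ are $\cF_j$-measurable. Given $\cF_j$, the variables $X$, $Y$ and $G_j$ are independent, $A_j$ is a function of $X$ alone, and $B_j$ is a function of $Y$ alone. This is where the opposite orders are used. Let
\[
U_j=\E\left(A_j\,|\,\cF_j,X_j\right),\qquad W_j=\E\left(B_j\,|\,\cF_j,Y_j\right),\qquad d_j^2=\Var_jU_j,\qquad e_j^2=\Var_jW_j.
\]
Then $|U_j|,|W_j|,d_j,e_j\le1$, and the conditional expectation of the $j^{th}$ summand is
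\begin{equation}\label{eq:summand}
\E_j\left(U_jW_je^{i\theta\xi_j}\right)-\E_jU_j\cdot\E_jW_j\cdot e^{-\theta^2\sigma_j^2\tau_j^2/2}.
\end{equation}
Conditional independence and the Cauchy-Schwarz inequality give
\begin{align*}
\E_j(U_jW_j)&=\E_jU_j\cdot\E_jW_j,\\
\E_j(U_jW_j\xi_j)&=\E_j\big(U_j(X_j-a_j)\big)\cdot\E_j\big(W_j(Y_j-b_j)\big)=O(d_je_j),\\
\E_j(U_jW_j\xi_j^2)&=\big(\sigma_j^2\,\E_jU_j+O(d_j)\big)\big(\tau_j^2\,\E_jW_j+O(e_j)\big)\\
&=\sigma_j^2\tau_j^2\,\E_jU_j\cdot\E_jW_j+O(d_j+e_j).
\end{align*}
We substitute in (\ref{eq:summand}) the expansions
\[
e^{i\theta\xi_j}=1+i\theta\xi_j-\tfrac12\theta^2\xi_j^2+O(|\theta|^3),\qquad e^{-\theta^2\sigma_j^2\tau_j^2/2}=1-\tfrac12\theta^2\sigma_j^2\tau_j^2+O(|\theta|^3).
\]
The main terms cancel, and (\ref{eq:summand}) is
\begin{equation}\label{eq:one}
O\left(|\theta|\,d_je_j+\theta^2(d_j+e_j)+|\theta|^3\right)~=~O\left(|\theta|\left(d_j^2+e_j^2+\theta^2\right)\right).
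\end{equation}

{\it Adding up}. By (\ref{eq:one}), it is enough to show that
\begin{equation}\label{eq:bessel}
\sum_j\E d_j^2\le2+8n\theta^2\qquad\mbox{and}\qquad\sum_j\E e_j^2\le1.
\end{equation}

For the first bound, consider the martingale $m_j=\E\left(e^{i\theta\ip XY}\,|\,Y,X_{\le j}\right)$, $0\le j\le n$. Its increments are orthogonal, so $\sum_j\E|m_j-m_{j-1}|^2\le1$. Write
\[
e^{i\theta\ip XY}=u_j\cdot e^{i\theta X_j(Y_j-b_j)}\cdot A_j,\qquad u_j=\exp\Big(i\theta\sum_{k<j}X_kY_k\Big).
\]
Since $X$ is independent of $(Y,G_1,\dots,G_n)$, and $A_j$ depends only on $X$ and $Y_{>j}$, we have
\[
U_j=\E\left(A_j\,|\,Y,X_{\le j}\right)\qquad\mbox{and}\qquad d_j^2=\Var\left(U_j\,|\,Y,X_{<j}\right).
\]
In particular $|m_j-u_jU_j|\le2|\theta|$. Both $m_{j-1}$ and $u_j$ are functions of $(Y,X_{<j})$, and $|u_j|=1$. Therefore
\[
\E d_j^2~\le~\E\left|U_j-m_{j-1}/u_j\right|^2~\le~2\,\E|m_j-m_{j-1}|^2+8\theta^2,
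\]
and the first bound follows.

For the second bound, let $m_j'=\E\left(e^{i\theta Z}\,|\,X,G_1,\dots,G_n,Y_{\ge j}\right)$. This is a martingale as $j$ runs from $n+1$ down to $1$. Write
\[
e^{i\theta Z}=u_j'B_j,\qquad u_j'=\exp\Big(i\theta\Big(b_jX_j+\sigma_j\tau_jG_j+\sum_{k>j}Z_k\Big)\Big).
\]
Here $u_j'$ depends on $Y$ only through $Y_{>j}$, and $B_j$ depends only on $Y$, $X_{<j}$ and $G_{<j}$. Hence $m_j'=u_j'W_j$ and $m_{j+1}'=u_j'\,\E_jW_j$. So $\E e_j^2=\E|m_j'-m_{j+1}'|^2$, and these numbers add up to at most $1$. This proves (\ref{eq:bessel}) and the proposition. \qed

We will use the proposition in the following form.

\begin{corollary}\label{cor:factor}
In the setting of Proposition~\ref{pro:main}, for every $w\ge0$ the variable $\ip XY/\sqrt n$ has a Gaussian factor of variance $w$, with error $C/\sqrt n+\E\,(w-V/n)_+$.
\end{corollary}

\begin{proof}
Let $L=\Lambda/\sqrt n+\sqrt{(V/n-w)_+}\,G$. Then
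\[
e^{-wt^2/2}\,\E e^{itL}=\E\exp\left(it\Lambda/\sqrt n-\tfrac12t^2\max\{V/n,w\}\right).
\]
Replacing the maximum by $V/n$ changes this by at most $\frac12t^2\,\E(w-V/n)_+$. Now apply the proposition with $\theta=t/\sqrt n$, and use $t^2\le|t|+|t|^3$.
\end{proof}

\section{Proof of Theorem~\ref{thm:clt}}\label{sec:clt}

By Corollary~\ref{cor:factor}, we have to bound $V$ from below in terms of entropy. This takes two lemmas, whose proofs are deferred to Section~\ref{sec:rest}.

Define a function $v$ on $(-\infty,1]$ by $v(H(\e))=4\e(1-\e)$ for $0\le\e\le\frac12$, and $v(t)=0$ for $t<0$. A $\pm1$-valued random variable of entropy $h$ has variance $v(h)$.

\begin{lemma}\label{lem:v}
The function $v$ is nondecreasing, convex and $2$-Lipschitz. For $0\le s,t\le1$ we have $v(s)v(t)\ge v(s+t-1)$.
\end{lemma}

Let $h_j$ be the Shannon entropy of the conditional distribution of $X_j$ given $X_{<j}$. It is a random variable, determined by $X_{<j}$. Similarly, let $h_j'$ be the entropy of the conditional distribution of $Y_j$ given $Y_{>j}$. Let
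\[
\Delta=\Big(H_q(X)+H_q(Y)-\sum_j\left(h_j+h_j'\right)\Big)_+.
\]

\begin{lemma}\label{lem:entropy}
If the coordinates of $X$ and $Y$ lie in a finite set $\Sigma$, then $\E\Delta\le C\sqrt n$, where $C$ depends only on $q$ and $|\Sigma|$.
\end{lemma}

Let $w=4\e(1-\e)$. Lemma~\ref{lem:v} and Jensen's inequality give, pointwise,
\[
\frac Vn=\frac1n\sum_jv(h_j)\,v(h_j')~\ge~v\Big(\frac1n\sum_j(h_j+h_j')-1\Big)~\ge~v\Big(H(\e)-\frac\Delta n\Big)~\ge~w-\frac{2\Delta}n.
\]
By Lemma~\ref{lem:entropy}, $\E(w-V/n)_+=O_q(1/\sqrt n)$. The first claim of the theorem now follows from Corollary~\ref{cor:factor}.

For the second claim, and twice more below, we need a special case of the {\it combinatorial central limit theorem} \cite{H}. Let $u,u'\in\R^n$ have empirical means $m,m'$ and empirical variances $s^2,s'^2$, and let $\pi$ be a uniformly random permutation. Then $n^{-1/2}\big(\sum_ju_ju'_{\pi(j)}-nmm'\big)$ has mean zero and variance $\frac n{n-1}s^2s'^2$. If the entries are bounded uniformly in $n$, and $s,s'$ converge to positive limits, then this variable converges in distribution to a Gaussian with the limiting variance.

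Let $X$ be uniform on the vectors with $n/2$ negative coordinates, and let $Y$ be uniform on those with $\lfloor\e n\rfloor$ negative coordinates. Stirling's formula gives the stated entropies. The empirical variances are $1$ and $4\e(1-\e)+o(1)$, and $X$ has empirical mean zero. This gives the stated limit. \qed

\section{Proof of Theorem~\ref{thm:cut}}\label{sec:cut}

We prove the lower bounds first, and then construct the matching polytopes.

The nonnegative rank $\rk(M)$ of a nonnegative matrix $M$ is the least $N$ such that $M(x,y)=\sum_{j=1}^Nf_j(x)g_j(y)$ with $f_j,g_j\ge0$. We recall Yannakakis' argument \cite{Y}. Let $K$ be an affine image of a polyhedron with $N$ inequalities. Let $p_x$ be points of $K$, and let $\ell_y$ be affine functions which are nonnegative on $K$. By Farkas' lemma, the lift of $\ell_y$ to the polyhedron is a nonnegative combination of the $N$ slack functions and the constant $1$. Evaluating at a preimage of $p_x$ shows that the matrix $\ell_y(p_x)$ has nonnegative rank at most $N+1$.

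For $x,y\in\sqrt n\,S^{n-1}$ take $p_x=\alpha(xx^T-I)$ and $\ell_y(A)=\frac1ny^T(I+A)y$. Each $\ell_y$ is nonnegative on $\PSD$, and $\ell_y(p_x)$ equals
\[
M_\alpha(x,y)=1-\alpha+\alpha S^2,\qquad\mbox{where}\quad S=S(x,y)=\ip xy/\sqrt n.
\]
Hence (\ref{eq:exact}) and (\ref{eq:approx}) follow from the case $\Omega=\Q$ of the next claim.

\begin{proposition}\label{pro:rank}
Fix $0<\alpha\le1$ and let $\e=\frac{1-\sqrt\alpha}2$. For every nonempty $\Omega\subseteq\Q$, the restriction of $M_\alpha$ to $\Omega\times\Q$ has nonnegative rank at least
\[
|\Omega|\cdot2^{-H(\e)n-o(n)}.
\]
The term $o(n)$ does not depend on $\Omega$. For $\alpha=1$ it is $O(n^{5/6}\log n)$.
\end{proposition}

The plan is to find a function of $S$ whose mean is nonnegative in the presence of a Gaussian factor, but is negative under the weight $M_\alpha$.

{\it The test function}. Fix an even Schwartz function $k_0\ge0$ with compactly supported Fourier transform, such that $\int k_0(u)(u^2-1)\,du<0$. To get one, square a nonzero real even function whose Fourier transform is smooth and compactly supported, and rescale the variable. For $b>0$ and $0<w<1$ write
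\[
k(s)=k_0(s/b)=\int\hat k(t)e^{its}\,dt,\qquad\hat\psi(t)=\hat k(t)\,e^{wt^2/2},\qquad\psi(s)=\int\hat\psi(t)e^{its}\,dt.
\]
Then $\psi$ is a real Schwartz function, and $\E\psi(u+\sqrt w\,G)=k(u)$ for all $u$. Let $\|\psi\|_*=\int|\hat\psi(t)|\left(|t|+|t|^3\right)dt$. If $S$ has a Gaussian factor of variance $w$ with error $\delta$, then integrating Definition~\ref{def:factor} against $\hat\psi$ gives
\begin{equation}\label{eq:positive}
\E\psi(S)~\ge~\E k(L)-\delta\|\psi\|_*~\ge~-\delta\|\psi\|_*.
\end{equation}
On the other hand, let $G'$ be a centered Gaussian of variance $1-w$. Gaussian integration by parts gives
\begin{align}
\E\,\psi(G)\left(1-\alpha+\alpha G^2\right)&=\E\psi(G)+\alpha\,\E\psi''(G)=\E k(G')+\alpha\,\E k''(G')\nonumber\\
&=\E\,k(G')\left(\frac{\alpha G'^2}{(1-w)^2}-\frac{w-(1-\alpha)}{1-w}\right).\label{eq:negative}
\end{align}
For a fixed $w>1-\alpha$ this is negative once $b$ is small, since the first term is $O(b^3)$ and the second is of order $b$.

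\begin{lemma}\label{lem:separation}
Let $\Omega,\Omega'$ be finite subsets of $\sqrt n\,S^{n-1}$, let $\E_0$ be the uniform average over $\Omega\times\Omega'$, and assume $\E_0S^2\le2$. Let $D>0$. Suppose that $S$ has a Gaussian factor of variance $w$, with error $\delta$, under every product distribution on $\Omega\times\Omega'$ whose density with respect to the uniform distribution is at most $D$. Then the restriction $M$ of $M_\alpha$ to $\Omega\times\Omega'$ satisfies
\[
\rk(M)~\ge~\frac D{n\|\psi\|_\infty}\Big(-\E_0\big(\psi(S)M\big)-2\delta\|\psi\|_*\Big).
\]
\end{lemma}

\begin{proof}
Let $M(x,y)=\sum_{j=1}^Nf_j(x)g_j(y)$ with nonzero nonnegative terms, and let $\lambda_j=\E_0f_jg_j$. Then $\sum_j\lambda_j=\E_0M\le2$. Since $M\le n$, the product density $f_jg_j/\lambda_j$ is at most $n/\lambda_j$.

If $\lambda_j\ge n/D$, then by (\ref{eq:positive}) the $j^{th}$ term contributes at least $-\lambda_j\delta\|\psi\|_*$ to $\E_0(\psi(S)M)$. Otherwise it contributes at least $-n\|\psi\|_\infty/D$. Hence $\E_0(\psi(S)M)\ge-2\delta\|\psi\|_*-Nn\|\psi\|_\infty/D$.
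\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:rank}]
Let $\e<\e'<\frac12$ and $w=4\e'(1-\e')$. Since $4\e(1-\e)=1-\alpha$, we have $1-\alpha<w<1$. Take $\Omega'=\Q$ and $D=|\Omega|\cdot2^{-H(\e')n}$.

A product distribution of density at most $D$ gives each pair $(x,y)$ probability at most $2^{-(1+H(\e'))n}$. So its marginals satisfy $H_2(X)+H_2(Y)\ge(1+H(\e'))n$. By Theorem~\ref{thm:clt}, Lemma~\ref{lem:separation} applies with $\delta=O(1/\sqrt n)$, where the constant is absolute. Under the uniform distribution on $\Omega\times\Q$, the variable $S$ is a normalized sum of $n$ independent uniform signs, whatever $\Omega$ is.

First keep $\e'$ fixed, and fix $b$ so that (\ref{eq:negative}) is negative. The function $\psi(s)(1-\alpha+\alpha s^2)$ is bounded and continuous, so $\E_0(\psi(S)M)$ converges to (\ref{eq:negative}). The lemma gives $\rk(M)\ge cD/n$ for large $n$, with $c=c(\alpha,\e')>0$. Since $\e'>\e$ was arbitrary, the first claim follows.

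Now let $\alpha=1$. Choose $\e'$ so that $w=An^{-1/6}$, where $A$ is a large constant, and take $b=\sqrt w$. Then $\psi(s)=\psi_0(s/\sqrt w)$ for a fixed Schwartz function $\psi_0$. Hence $\|\psi\|_\infty=O(1)$ and $\|\psi\|_*=O(w^{-3/2})$. Substituting $G'=\sqrt w\,u$ shows that (\ref{eq:negative}) equals
\[
\big(1+o(1)\big)\,\frac{w^{3/2}}{\sqrt{2\pi}}\int k_0(u)(u^2-1)\,du~\le~-c\,w^{3/2},
\]
for an absolute $c>0$. The function $s^2\psi(s)$ has total variation $O(w)$. By the Berry-Esseen theorem, $\E_0(\psi(S)M)$ therefore differs from (\ref{eq:negative}) by $O(w/\sqrt n)$. Altogether,
\[
-\E_0\big(\psi(S)M\big)-2\delta\|\psi\|_*~\ge~c\,w^{3/2}-O\big(w^{-3/2}n^{-1/2}\big)~=~\left(cA^{3/2}-O(A^{-3/2})\right)n^{-1/4}.
\]
For a large enough $A$ this is at least $n^{-1/4}$. So $\rk(M)$ is at least a constant multiple of $Dn^{-5/4}$. Finally, $\e'\le w$, and hence $H(\e')n=O(n^{5/6}\log n)$.
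\end{proof}

{\it Unweighted graphs}. We justify the comment following Theorem~\ref{thm:cut}. Leaving one vertex isolated if necessary, assume that $n$ is even, and let $\Omega=\{x\in\Q:\sum_jx_j=0\}$. For $y\in\Q$ let $T=\{j:y_j=1\}$. A vector $x\in\Omega$ cuts exactly $|T|^2/4-\ip xy^2/16$ edges of the clique on $T$. A relaxation which is exact for unweighted graphs has value at most $|T|^2/4$ on this clique. The slacks of these inequalities at the cuts in $\Omega$ form a multiple of $M_1$, so Proposition~\ref{pro:rank} applies.

{\it Tightness}. For $\alpha=1$ take $K=\CUT$. For $\alpha<1$ we use the next lemma, which also covers the sphere.

\begin{lemma}\label{lem:upper}
Let $\Omega$ be $\Q$ or $\sqrt n\,S^{n-1}$. Fix $0<\alpha<1$ and let $n$ be large. For $x\in\Omega$ let $p$ be the uniform measure of the cap $\left\{z\in\Omega:\ip zx\ge n\sqrt{\alpha+4/n}\right\}$. Then there is a polytope $K$ with at most $\lceil2n^{10}/p\rceil$ vertices and $\alpha\cdot C(\Omega)\subseteq K\subseteq C(\Omega)$.
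\end{lemma}

\begin{proof}
Write $C=C(\Omega)$. We first note that $C$ contains every matrix $A$ in its linear span whose entries are at most $n^{-2}$ in absolute value. For the sphere, such an $A$ is traceless and $I+A\succeq0$. For the cube, $A$ has zero diagonal, so it is a convex combination of the matrices $\pm(E_{jk}+E_{kj})$, $j<k$, where $E_{jk}$ are the matrix units. These matrices are the averages of $xx^T-I$ over the sets $\{x_jx_k=\pm1\}$.

Let $z$ be uniform in the cap around $x$. By symmetry, $\E zz^T-I=\beta(xx^T-I)$ for a number $\beta$ independent of $x$. Evaluating both quadratic forms at $x$ gives
\[
1~\ge~\beta=\frac{\E\ip zx^2-n}{n^2-n}~\ge~\alpha+\frac2n .
\]
Sample $\lceil2n^{10}/p\rceil$ independent uniform points $z\in\Omega$, and let $K$ be the convex hull of the corresponding matrices $zz^T-I$. Fix $x$. The entries of $zz^T$ lie in $[-n,n]$. By the Chernoff and Hoeffding bounds, the following two statements hold except with probability $O(n^2e^{-n^2/2})$. At least $n^{10}$ of the points fall in the cap around $x$. The average of $zz^T-I$ over these points is within $n^{-3}$ of $\beta(xx^T-I)$ in every entry.

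The set $\Omega$ has an $n^{-4}$-net of size $e^{O(n\log n)}$. By the union bound, for some sample these statements hold at all points of the net. Then for every $x\in\Omega$ the matrix $\beta(xx^T-I)$ is within $2n^{-3}$, in every entry, of a point of $K$. Hence $\beta C\subseteq K+\frac2nC$. Comparing support functions gives $\left(\beta-\frac2n\right)C\subseteq K$. Since $0\in C$, this implies $\alpha C\subseteq K$.
\end{proof}

On the cube the cap is a Hamming ball of radius $\e n+O(1)$, so $p=2^{-(1-H(\e))n+o(n)}$. This finishes the proof of Theorem~\ref{thm:cut}. \qed

\section{Remaining proofs}\label{sec:rest}

\subsubsection*{Proof of Lemma~\ref{lem:v}}

Write $t=H\left(\frac{1-a}2\right)$ with $0<a<1$. Then $v(t)=1-a^2$ and $\frac{dt}{da}=-\frac{\operatorname{artanh}a}{\ln2}$. Hence
\[
v'(t)=2\ln2\cdot\frac a{\operatorname{artanh}a},\qquad\frac{v(t)}{v'(t)}=\frac1{2\ln2}\Big(1-\sum_{m\ge1}\frac{2a^{2m}}{4m^2-1}\Big).
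\]
Both expressions decrease in $a$, and so increase in $t$. The first lies in $(0,2)$. Since $v(0)=0$, this gives the first claim. The second shows that $\ln v$ is concave on $(0,1]$. If $s+t>1$, then $s$ and $t$ lie between $s+t-1$ and $1$, and concavity gives $v(s)v(t)\ge v(s+t-1)\,v(1)=v(s+t-1)$. If $s+t\le1$, then $v(s+t-1)=0$. \qed

\subsubsection*{Proof of Lemma~\ref{lem:entropy}}

Let $P$ be the distribution of $X$ and let $J=-\log P(X)$. Since $\E P(X)^{q-1}=2^{-(q-1)H_q(X)}$, Markov's inequality gives $\Pr\{J\le H_q(X)-t\}\le2^{-(q-1)t}$. Hence $\E(H_q(X)-J)_+\le\frac1{(q-1)\ln2}$.

Next, $J-\sum_jh_j$ is the sum of the martingale differences $-\log P(X_j\,|\,X_{<j})-h_j$. Each has second moment at most $2|\Sigma|$, because $p\log^2p\le2$ on $[0,1]$. So $\E\left|J-\sum_jh_j\right|\le\sqrt{2|\Sigma|n}$. The same two bounds hold for $Y$, and adding the four bounds proves the lemma. \qed

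\subsubsection*{Proof of Theorem~\ref{thm:psd}}

The upper bound is Lemma~\ref{lem:upper}, since on the sphere the cap has measure $p=(1-\alpha)^{n/2+o(n)}$.

For the lower bound, fix $0<R<\frac12\log\frac1{1-\alpha}$, and fix $w$ with $1-\alpha<w<2^{-2R}$. It suffices to find a finite $\Omega\subseteq\sqrt n\,S^{n-1}$ such that $M_\alpha$ has nonnegative rank at least $2^{Rn-o(n)}$ on $\Omega\times\Omega$.

Let $\mu$ be the distribution on the integers $|j|\le r=\lfloor m^{3/2}\rfloor$ with $\mu(j)$ proportional to $e^{-j^2/(2m^2)}$. Let $s^2$ be its variance and $h$ its entropy. As $m\to\infty$ we have $s\sim m$ and $2^{2h}\sim2\pi em^2$. So we can fix $m$ such that
\begin{equation}\label{eq:choice}
2^{-2R}\left(\frac{2^{2h}}{2\pi es^2}\right)^2-\frac{r^2}{s^4}~>~w .
\end{equation}
Let $u\in\mathbb Z^n$ have $\lfloor n\mu(j)\rfloor$ entries equal to $j$ for each $j\ne0$, and all other entries zero. Let $\gamma=\sqrt n/|u|$, so that $\gamma\to1/s$. Let $\Omega$ be the set of vectors obtained by permuting the coordinates of $\gamma u$. Then $|\Omega|=2^{hn-o(n)}$, and the vectors in $\Omega$ have empirical mean $0$ and empirical variance $1$. By the combinatorial central limit theorem, under the uniform distribution on $\Omega\times\Omega$ we have $\E_0S^2=\frac n{n-1}$, and $S$ converges in distribution to $G$.

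Let $(X,Y)$ have a product distribution on $\Omega\times\Omega$ of density at most $D=2^{Rn}$. Then $H_2(X)+H_2(Y)\ge(2h-R-o(1))n$. An integer-valued random variable with variance $\sigma^2$ and entropy $h_0$ satisfies $\sigma^2+\frac1{12}\ge\frac{2^{2h_0}}{2\pi e}$. Indeed, adding an independent uniform variable on $[-\frac12,\frac12]$ gives a density of differential entropy $h_0$, and Gaussians maximize differential entropy for a given variance. We apply this to the conditional distributions of $X_j/\gamma$ and $Y_j/\gamma$, whose variances are at most $r^2$. In the notation of Section~\ref{sec:clt}, with $q=2$, we get
\[
\gamma^{-4}\sigma_j^2\tau_j^2~\ge~\frac{2^{2(h_j+h_j')}}{(2\pi e)^2}-r^2.
\]
Averaging over $j$ and using convexity of the exponential,
\[
\frac Vn~\ge~\gamma^4\left(\frac{2^{\,4h-2R-o(1)-2\Delta/n}}{(2\pi e)^2}-r^2\right).
\]
By (\ref{eq:choice}) and Lemma~\ref{lem:entropy}, $V/n\ge w$ with probability $1-o(1)$, uniformly over these product distributions. The coordinates are bounded independently of $n$, so Corollary~\ref{cor:factor} gives a Gaussian factor of variance $w$ with error $o(1)$.

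Fix $b$ so that (\ref{eq:negative}) is negative. Lemma~\ref{lem:separation} now shows that the nonnegative rank is at least a constant multiple of $2^{Rn}/n$. \qed

\subsubsection*{Proof of Theorem~\ref{thm:gh}}

The expression $g\sqrt{(1-w)/w}$ is strictly decreasing in $w$, and $\e$ was chosen so that it equals $z$ at $w=4\e(1-\e)$.

We begin with the lower bound. If it fails, there is $\e<\e'<\frac12$ such that, along a sequence of values of $n$, there are protocols of cost $c_n$ with $c_n-(1-H(\e'))n\to-\infty$. Let $w=4\e'(1-\e')$.

Once the coins are fixed, the protocol partitions $\Q\times\Q$ into at most $2^{c_n+1}$ rectangles, each with a constant output. Let the input be uniform, ignoring the promise. The rectangles with fewer than $2^{(1+H(\e'))n}$ points have total probability $o(1)$. On each of the other rectangles, $S$ has a Gaussian factor of variance $w$ with error $O(1/\sqrt n)$, by Theorem~\ref{thm:clt}.

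Define measures on the line by $\mu_n^\pm(U)=\Pr\{S\in U\mbox{ and the output is }\pm1\}$. Summing over the rectangles and averaging over the coins, we get nonnegative measures $\nu_n^\pm$ such that for every $t$
\begin{equation}\label{eq:measures}
\int e^{its}\,d\mu_n^\pm(s)~=~e^{-wt^2/2}\int e^{its}\,d\nu_n^\pm(s)+o(1).
\end{equation}
The measures $\mu_n^++\mu_n^-$ converge weakly to the law of $G$. By L\'evy's continuity theorem, $\nu_n^++\nu_n^-$ converge weakly to the law of a centered Gaussian $G'$ of variance $1-w$. Passing to a subsequence, $\nu_n^+$ converges to a measure which has a density $B$, with $0\le B\le1$, with respect to that law.

By (\ref{eq:measures}), $\mu_n^+$ then converges to the measure whose density with respect to the law of $G$ is the continuous function
\[
p(s)=\E\left(B(G')\,\big|\,G'+\sqrt w\,G=s\right)=\E\,B\left((1-w)s+\sqrt{w(1-w)}\,G\right).
\]
Correctness of the protocol gives $\mu_n^+\ge(1-\eta)(\mu_n^++\mu_n^-)$ on $(g,\infty)$, and $\mu_n^+\le\eta(\mu_n^++\mu_n^-)$ on $(-\infty,-g)$. Hence $p(g)\ge1-\eta$ and $p(-g)\le\eta$. But $p(g)-p(-g)$ is at most the total variation distance between the Gaussians with means $\pm(1-w)g$ and variance $w(1-w)$. This distance is
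\[
2\Phi\left(g\sqrt{(1-w)/w}\right)-1~<~2\Phi(z)-1~=~1-2\eta,
\]
a contradiction.

For the upper bound, fix $0<\e'<\e$, and let $w=4\e'(1-\e')$ and $d=\lfloor\e'n\rfloor$. The public coins provide a list of $\left\lceil n2^n/\binom nd\right\rceil$ independent uniform points. The first player sends the index of the first point $x'$ in the list at Hamming distance exactly $d$ from $x$. Such a point exists except with probability $e^{-n}$, and it is then uniform on the Hamming sphere around $x$. The message has $(1-H(\e'))n+O(\log n)$ bits. The second player outputs the sign of $\ip{x'}y$.

Write $\ip{x'}y=\sum_j(x_jy_j)(x_jx_j')$. The vector $(x_jx_j')_j$ is a random permutation of a sign vector with $d$ negative entries. Consider a sequence of inputs with $S\to s\in[g,\infty]$; negative values of $S$ are symmetric. If $s=\infty$, the error probability tends to zero by Chebyshev's inequality. If $s$ is finite, the combinatorial central limit theorem shows that $\ip{x'}y/\sqrt n$ converges in distribution to $\sqrt{1-w}\,s+\sqrt w\,G$.

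Every sequence of inputs has a subsequence of one of these kinds. So the worst-case error is at most $\Phi\left(-g\sqrt{(1-w)/w}\right)+o(1)$, which is below $\eta$ for large $n$. Letting $\e'\to\e$ completes the proof. \qed

\end{document}
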